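\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,cite}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{rem}[theorem]{Remark}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\w}{\mathbf w}
\newcommand{\bM}{\mathbf M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\vs}{\varsigma}
\newcommand{\moy}[1]{\langle #1\rangle}

\title{\bf The continuum limit of the correlation functions\\ of the XYZ spin 1/2 chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we consider the XYZ spin-1/2 chain as it approaches an arbitrary point $\Delta=\cos\gamma$, $0<\gamma<\pi$, of its critical line. We prove that all time-dependent ground state correlation functions of the spin component along the hard axis, and of its current, have a continuum limit. No subsequence is needed. The limit is a Poincar\'e covariant local quantum field which satisfies the Wightman axioms, has a mass gap and is not a generalised free field. It is a gradient $\partial_\mu\varphi$, and $\Box\varphi$ has scaling dimension $\beta^2/4\pi$ with $\beta^2=8(\pi-\gamma)$, as predicted by Luther's identification with the sine-Gordon model. The result covers the repulsive and the attractive regime. The proof works with the elements of the monodromy matrix as bounded operators and uses neither Bethe roots nor form factor expansions.
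\end{abstract}

\tableofcontents

\section{Introduction}

In this paper, we prove that the XYZ spin 1/2 chain defines a relativistic quantum field theory near every point of its critical line $-1<\Delta<1$. Our starting point is the work of Niccoli and Terras \cite{NT}, who used the monodromy matrix and the solution of the quantum inverse problem to express blocks of equal-time correlation functions on $m$ sites of the open chain as $m$-fold integrals. Such formulae are suited to short distances. Close to criticality, the universal regime is that of distances and times comparable to the diverging correlation length. We treat this regime, in the bulk of the chain.

What should happen there has been known for fifty years. From Baxter's solution of the eight-vertex model \cite{Bax} and the excitation energies of Johnson, Krinsky and McCoy \cite{JKM}, Luther \cite{Lut} argued that the continuum limit is the massive Thirring model, that is \cite{Col} the sine-Gordon model, with $\beta^2=8(\pi-\gamma)$ for $\Delta=\cos\gamma$. He recovered in this way the masses of \cite{DHN}. The scattering matrix and the form factors of this theory were then found by the bootstrap \cite{ZZ,Smi}, and the vertex operator approach gave formulae for the lattice correlation functions \cite{LP}.

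On the rigorous side, the free fermion point $\gamma=\pi/2$ is well understood \cite{VT,BW,BMR}, and the constructive renormalisation group controls a small neighbourhood of it \cite{BM,BFM}. Far from this point, recent results concern the massless limit of the critical six-vertex model \cite{DKLM,ADHLM,OAI}, or Euclidean sine-Gordon measures defined directly from the continuum action \cite{Mey,BRV,Bha}. Starting from the bootstrap, local theories have been constructed for scalar scattering matrices without bound states \cite{Lec}, and wedge-local fields for some with bound states \cite{CT}. The Wightman axioms for the sinh-Gordon bootstrap are obtained in \cite{KS} under a convergence conjecture. To our knowledge, the existence of the continuum limit of the XYZ chain at a general coupling has remained open.

Our main results are Theorems~\ref{th-main} and~\ref{th-sg}. For every $\gamma\in(0,\pi)$, all the time-dependent correlation functions of the rescaled spin $\sigma^x_n/a$ and of its current converge, as the lattice spacing $a$ tends to zero, to those of a Wightman field $j_\mu$ with a mass gap. This field is curl-free and not Gaussian. The K\"all\'en--Lehmann measure of its potential has a finite moment of order $p$ exactly when $p<4\gamma/\pi$, which is Luther's relation between $\beta$ and $\gamma$. We do not compute the scattering matrix, nor do we prove that the limit coincides with one of the Euclidean or bootstrap constructions. The sine-Gordon model is recognised here through the anomalous dimension of the interaction term and the form of the spectrum.

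The proof has three ingredients. The first is an inversion relation for the transfer matrix in operator norm. It implies that every eigenvalue is close to a Blaschke product, whose zeros play the role of particles. This description of the eigenvalues is due, heuristically, to Kl\"umper and Zittartz \cite{KZ}; for an inversion relation in Hilbert--Schmidt norm see \cite{IMP}. The second is that the spin is a value of a bounded analytic operator function of the spectral parameter, as in the inverse problem \cite{MT}. Between states of low energy this function is essentially antiperiodic, and Cauchy's formula gives both the renormalisation of the spin and its limit. Shifts of the spectral parameter become Lorentz boosts, as anticipated in \cite{Tet,Tha,DdV}. The third is a bound on the derivative of the ground state with respect to the elliptic modulus, which removes the need for subsequences. It rests on a two-site relation of reduced qKZ type \cite{BJMST,AK}.

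The plan is as follows. Section~\ref{sec-model} sets up the algebraic framework. Section~\ref{sec-spec} describes the spectrum of the transfer matrix of a long chain, and Section~\ref{sec-low} the action of local operators at low energy. In Section~\ref{sec-crit} we prove that the ground state converges at the critical line, and in Section~\ref{sec-states} we construct the limiting space of states. The main theorems are in Section~\ref{sec-corr}. Two proofs are deferred to the appendices.

\section{The XYZ spin chain: general algebraic framework}\label{sec-model}

Fix $\gamma\in(0,\pi)$. For $L=2\ell>0$, set
\begin{equation}
\kappa=\frac\gamma\pi,\quad \xi=\frac1\kappa-1,\quad y_0=\frac\pi2\min(1,\xi),\qquad
\eta=-\frac{i\pi^2}{L},\quad \omega=\frac{i\pi}{\kappa L},\quad a=4e^{-\ell}.
\end{equation}
Let $\theta_j(\lambda)=\theta_j(\lambda|\omega)$ be the Jacobi theta functions, and write $(\theta_{(0)},\theta_{(x)},\theta_{(y)},\theta_{(z)})=(\theta_1,\theta_4,\theta_3,\theta_2)$. On a ring of even length $N$ we consider
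\begin{equation}\label{Ham}
H=\sum_{n=1}^N h_n,\qquad
h_n=\frac{\eta\,\theta_1'(0)}{2\pi\,\theta_1(\eta)}\sum_{\alpha=x,y,z}J_\alpha\,\sigma_n^\alpha\sigma_{n+1}^\alpha,\qquad
J_\alpha=\frac{\theta_{(\alpha)}(\eta)}{\theta_{(\alpha)}(0)} .
\end{equation}
These are the couplings of \cite{NT} in the domain $|J_x|<J_y<J_z$, and the prefactor is positive. The limit $L\to0$ is the Ising limit, and $L\to\infty$ is the critical one. By Jacobi's imaginary transformation, $h_n$ is analytic in $e^{-\kappa L}$ near $0$, and
\begin{equation}\label{hcrit}
h_n\to\frac{\kappa}{2\sin\gamma}\big(\cos\gamma\,\sigma^x_n\sigma^x_{n+1}+\sigma^y_n\sigma^y_{n+1}+\sigma^z_n\sigma^z_{n+1}\big),\qquad
\frac{J_z}{J_y}-1\sim8\sin^2\!\gamma\,\Big(\frac a4\Big)^{2\kappa}.
\end{equation}
The operators whose limit we study are
\begin{equation}\label{jlat}
j_0(n)=a^{-1}\sigma^x_n,\qquad j_1(n)=a^{-1}\,i[h_n,\sigma^x_n].
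\end{equation}

Let $V=\mathbb C^2$ and $\sigma^0=1$. The eight-vertex R-matrix \cite{Bax,Skl} is
\begin{equation}
R(u)=\frac12\sum_{\alpha=0,x,y,z}\frac{\theta_{(\alpha)}(\pi u/L+\eta/2)}{\theta_{(\alpha)}(\eta/2)}\;\sigma^\alpha\otimes\sigma^\alpha .
\end{equation}
It satisfies the Yang--Baxter equation. Denote by $\mathsf P$ the permutation and by $O^\vee=\sigma^yO^t\sigma^y$ the crossing map on an auxiliary space. We shall use the standard identities
\begin{gather}
R(0)=\mathsf P,\qquad \mathsf PR'(0)=ih+\text{const},\qquad R(u)R(-u)=q(u),\notag\\
R(u)^*=R(-\bar u),\qquad R(u)^\vee=-R(i\pi-u),\label{Rid}\\
R(u+L)=-\sigma_1^zR(u)\sigma_1^z,\qquad R(u+i\pi/\kappa)=f(u)\,\sigma_1^xR(u)\sigma_1^x .\label{Rper}
\end{gather}
Here $f$ is a scalar of modulus one on the line $\Im u=-\pi\xi/2$. The scalar $q$ is positive on $\mathbb R$ and vanishes exactly on $\pm i\pi+L\mathbb Z+(i\pi/\kappa)\mathbb Z$. All the $R(u)$ are diagonal in the Bell basis, and each eigenvalue $r$ satisfies $r(u)r(-u)=q(u)$. By Hurwitz's theorem, the positions and orders of the zeros of $r$ in $|\Re u|<L$ therefore do not depend on $L$.

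The imaginary transformation also gives the behaviour at large $L$. On compact sets, $R(u)$ tends to the six-vertex R-matrix. The latter commutes with $\sigma^x_1+\sigma^x_2$, and its weights in the eigenbasis of $\sigma^x$ are proportional to
\begin{equation}\label{6v}
\sinh\kappa(u-i\pi),\qquad \sinh\kappa u,\qquad -i\sin\gamma .
\end{equation}
For $0\le\pm\Re u\le L$ and bounded $\Im u$,
\begin{equation}\label{Ras}
R(u)=\text{scalar}\times\Big[e^{\mp i\gamma\,\sigma^x\otimes\sigma^x/2}+O\big(e^{-\kappa|\Re u|}+e^{-\kappa(L-|\Re u|)}\big)\Big],
\end{equation}
and the derivative of the bracket with respect to $L$ obeys the same bound as the error.

Expand $\log q(u)=\sum_p q_pe^{ipu}$, $p\in(2\pi/L)\mathbb Z$, and put
$\log\mathsf k(u)=\sum_pq_pe^{ip(u-i\pi/2)}/(2\cosh\frac{p\pi}2)$.
This converges for $-2y_0<\Im u<\pi+2y_0$. The matrix $\mathsf R=R/\mathsf k$ satisfies \eqref{Rid} with $q=1$, so it is unitary for real $u$. We define the monodromy matrix and two of its components by
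\begin{equation}
M(u)=\mathsf R_{0N}(u-\ell)\cdots\mathsf R_{01}(u-\ell),\qquad T(u)=\tr_0M(u),\qquad S(u)=\tr_0[\sigma_0^xM(u)].
\end{equation}
They satisfy
\begin{gather}
R_{12}(u-v)M_1(u)M_2(v)=M_2(v)M_1(u)R_{12}(u-v),\label{RTT}\\
M(u+i\pi)=(M(u)^{-1})^\vee,\qquad T(u)^*=T(\bar u+i\pi),\qquad S(u)^*=-S(\bar u+i\pi),\label{cross}
\end{gather}
as well as $T(u+L)=T(u)$ and $S(u+L)=-S(u)$. The $T(u)$ are commuting normal operators. The operator $U=T(\ell)$ translates the chain by one site, and $T(\ell)^{-1}T'(\ell)=iH+\text{const}$.

By \emph{the strip} we mean $0\le\Im u\le\pi$. The entries of $M$ have norm at most $1$ on both edges, by unitarity and \eqref{cross}, hence in the whole strip. The same holds for the monodromy matrix of any block of sites. Likewise, derivatives of order $s$ are $O(N^s)$.

Two commutator estimates follow from \eqref{Ras}, with constants independent of $N$ and of large $L$. First, \eqref{RTT} gives $T(u)S(v)=\tr[R\sigma_2^xR^{-1}M_2(v)M_1(u)]$, so that
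\begin{equation}\label{com1}
\|[T(u),S(v)]\|\le C_v\,e^{-\kappa|\Re u|}\qquad(u,v\text{ in the strip},\ |\Re u|\le\ell).
\end{equation}
Second, call a local operator $A$ \emph{neutral} if it commutes with $\sum_n\sigma^x_n$. Applying \eqref{Ras} on the support of $A$, we get
\begin{equation}\label{com2}
\|[T(u),A]\|\le C_A\,e^{-\kappa|\Re u-\ell|}\qquad(u\text{ in the strip},\ 0\le\Re u\le L).
\end{equation}
We shall also use the Lieb--Robinson bound \cite{LR,NSY}. There is $v_*$, independent of $N$ and of $L\ge1$, such that for $A$ local and any $B$ supported at distance $d$ from it,
\begin{equation}\label{LR}
\|[e^{itH}Ae^{-itH},B]\|\le C\|A\|\,\|B\|\,e^{v_*|t|-d},
\end{equation}
where $C$ depends only on the size of the support of $A$.

\section{The transfer matrix of a long chain}\label{sec-spec}

We always let $N\to\infty$ before $L\to\infty$. We write $X\approx Y$ if $X-Y$, and each of its derivatives in the spectral parameters, is $O(N^{-\infty})$ in norm, uniformly in the indicated domain and locally uniformly in $L$. All our functions have polynomially bounded derivatives, so by interpolation it is enough to estimate $X-Y$ itself.

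\subsection{The inversion relation}

\begin{prop}\label{prop-mix}
Let $M$ be the monodromy matrix of $n$ consecutive sites, and write
\[
M(u)\,\sigma^\alpha M(u)^{-1}=1\otimes B_{0\alpha}(u)+\sum_{\alpha'=x,y,z}\sigma^{\alpha'}\otimes B_{\alpha'\alpha}(u),\qquad\alpha=x,y,z.
\]
For $y<y_0$ there are $C,c>0$, locally uniform in $L$, such that $\|B_{\alpha'\alpha}(u)\|\le Ce^{-cn}$ for $|\Im u|\le y$ and $\alpha'\neq0$.
\end{prop}

The proof is in Appendix~\ref{app-mix}. For the whole chain, put $\Sigma(u)=B_{0x}(u)$. It is holomorphic for $|\Im u|<y_0$ and satisfies $\Sigma(\bar u)=\Sigma(u)^*$. From \eqref{Rid},
\begin{equation}\label{Sigl}
\Sigma(\ell)=a\,j_0(1),\qquad \Sigma'(\ell)=a\,j_1(1).
\end{equation}

\begin{cor}\label{cor-mix}
Let $y<y_0$.

\textup{(i)} $T(u)T(u+i\pi)\approx1$ for $|\Im u|\le y$.

\textup{(ii)} $S(u)\approx\Sigma(u)T(u)$ for $0\le\Im u\le y$. For real $u$, $\Sigma(u)^2\approx1$ and
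\begin{equation}\label{Scross}
S(u+i\pi)\approx-T(u)^{-1}S(u)\,T(u)^{-1}.
\end{equation}

\textup{(iii)} Let $\bM=M_1(u_1)\cdots M_n(u_n)$ with real $u_j$, and let $O$ act on $V^{\otimes n}$. There is an operator $\hat O$ on the sites $1,\dots,N/2$ such that $\bM O\bM^{-1}\approx\hat O$. In particular,
\begin{equation}\label{Ohat}
\tr(O\bM)\approx\hat O\,T(u_1)\cdots T(u_n),\qquad \tr(O\bM^{-1})\approx T(u_n)^{-1}\cdots T(u_1)^{-1}\hat O .
\end{equation}
Each Taylor coefficient of $\bM O\bM^{-1}$ at $u_1=\dots=u_n=\ell$ acts only on a fixed number of sites, and is built from Taylor coefficients of $R$ at $0$.
\end{cor}

\begin{proof}
For (i), multiply the identity $\frac12\sum_\alpha\sigma^\alpha M\sigma^\alpha=\tr_0M$ by $M^{-1}$ and take the trace. By \eqref{cross}, this gives $T(u)T(u+i\pi)=1+B_{xx}+B_{yy}+B_{zz}$. For (ii), take the trace of $M\sigma^x=(M\sigma^xM^{-1})M$, and use \eqref{cross} and the self-adjointness of $\Sigma(u)$ for real $u$.

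For (iii), cut the first half of the ring into $n$ blocks of comparable lengths. Conjugation by the first block of $M_n$ makes $O$ trivial on $V_n$, up to an exponentially small error, and the rest of $M_n$ then commutes with it. The first two blocks of $M_{n-1}$ make the result trivial on $V_{n-1}$, and so on. Finally, for a block of $s$ sites the $B_{\alpha'\alpha}$ with $\alpha'\ne0$ vanish to order $s$ at $u=\ell$ (Appendix~\ref{app-mix}). The same argument with blocks of fixed length therefore gives the last assertion.
\end{proof}

\subsection{Eigenvalues and ground state}

Let $\cW$ be the locally compact space of finite multisets $\w=\{w_j=x_j+iy_j\}$ of even cardinality, invariant under $w\mapsto\bar w+i\pi$, with $y_0/2\le y_j\le\pi-y_0/2$. Define
\begin{equation}
b_\w(u)=\prod_j\frac{e^u-e^{w_j}}{e^u-e^{\bar w_j}},\qquad P^\pm=\sum_j e^{\pm x_j}\sin y_j,\qquad K=\frac{P^++P^-}2,\qquad P=\frac{P^+-P^-}2 .
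\end{equation}
Then $|b_\w|=1$ on the edges of the strip, $b_\w(u+i\pi)=1/b_\w(u)$, and, for $e^{\pm\Re u}\ge CP^\pm$,
\begin{equation}\label{bas}
b_\w(u)=1\mp2iP^\pm e^{\mp u}+O\big(|P^\pm e^{\mp u}|^2\big).
\end{equation}
For the lower sign we have used that $\sum_j2y_j\in2\pi\mathbb Z$.

\begin{prop}\label{prop-spec}
Let $y<y_0$ and let $N$ be large.

\textup{(i)} For every eigenvalue $t(u)$ of $T(u)$ there are a sign $\vs$ and $\w\in\cW$, with $-\ell\le x_j<\ell$ and $y\le y_j\le\pi-y$, such that in the strip
\[
t(u)\approx\vs\,\mathcal B_\w(u),\qquad \mathcal B_\w(u)=\prod_{m\in\mathbb Z}b_\w(u+mL).
\]

\textup{(ii)} Exactly two eigenvectors have $\w=\emptyset$, and their signs are opposite. They are the two lowest states of $H$.

\textup{(iii)} The mean value of a local operator in either of them has a limit as $N\to\infty$, which is the same for both.
\end{prop}

\begin{proof}
(i) By Corollary~\ref{cor-mix}, $t$ has no zeros within distance $y$ of the edges, and $|t|\approx1$ on them. Since $t(\bar u+i\pi)=\overline{t(u)}$, its zeros are symmetric, and their number per period is twice the winding number of $t$ along $[0,L]$. Let $\w$ be these zeros. The periodic harmonic function $\log|t/\mathcal B_\w|$ is exponentially small in the strip by the maximum principle. It is also exponentially small within distance $y$ of the strip, by the inversion relation. Hence $t/\mathcal B_\w$ is close to a constant of modulus one, and it is real on $\Im u=\pi/2$.

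(ii) Taking the logarithmic derivative at $\ell$, we find that the energy is, up to a common constant and $O(N^{-\infty})$,
\begin{equation}\label{energy}
\sum_{j}\sum_{m\in\mathbb Z}\frac{\sin y_j}{\cosh(\ell+mL-x_j)-\cos y_j}.
\end{equation}
This is bounded below uniformly in $N$ when $\w\ne\emptyset$. The operator $\frac1{2\pi i}\int_0^LT^{-1}T'\,du$ has the winding numbers as eigenvalues. Fix $L_1$. By Proposition~\ref{prop-mix} and the last paragraph of Appendix~\ref{app-mix}, for large $N$ this operator is well defined and continuous in $L\in[0,L_1]$. At $L=0$ it counts the bonds with equal values of $\sigma^z$, so its kernel is spanned by the two N\'eel states. The dimension of the kernel, and the eigenvalues $\pm1$ of $U$ on it, are constant by continuity.

(iii) The Hamiltonians $LH$ form a smooth family for $L\in[0,L_1]$. Their gap above the two lowest states is bounded below uniformly in $L$ and in large $N$. Away from $L=0$ this follows from \eqref{energy}. For small $L$, the proof of (i) runs in the variable $\lambda=\pi(u-\ell)/L$ with uniform errors, and shows that $-\log|\mathcal B_\w|$ is positive and harmonic for $0<\Im\lambda<1$. By Harnack's inequality, its normal derivative at $\lambda=0$ is at least a constant times the winding number.

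Along such a gapped path, the low-lying spectral subspaces are transported by the spectral flow \cite{BMNS,NSY}. This is a family of unitaries which commutes with translations and conjugates each local operator into one that converges in norm as $N\to\infty$. It maps the sum and the difference of the N\'eel states to our two eigenvectors, and (iii) follows.
\end{proof}

Let $\Omega$ be a ground state which is an eigenvector of $U$. Let $E_0$ be its energy, and write $\moy A=\moy{\Omega,A\Omega}$. For large $N$, $\Omega$ is one of the two vectors in (ii); we call the other one $\Omega'$. Replacing $M$ by $-M$ if necessary, we assume that $\vs=1$ on $\Omega$.

From now on $L$ is large, and the constants $C,c$ depend neither on $L$ nor on $N\ge N_0(L)$. We regard $\w$, $\vs$, $K$ and $P$ as operators on the chain. Up to $O(N^{-\infty})$, \eqref{energy} and \eqref{bas} give
\begin{equation}\label{glob}
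c\,aK\le H-E_0\le C\,aK,\qquad |U-\vs|\le C\,aK .
\end{equation}
For $E\ge1$, let $\Pi_{E,\vs}$ project on the eigenvectors with $K\le E$ and sign $\vs$. Put $r=\log E+C_0$, with $C_0$ a large constant. If $aE\le c$, then on the range of $\Pi_{E,\vs}$
\begin{gather}
a^{-1}(H-E_0)=K+O(aE^2),\qquad U=\vs\, e^{-iaP+O(a^2E^2)},\label{loc}\\
|\vs T(u)-1|\le CE\big(e^{-\Re u}+e^{\Re u-L}\big)\le\tfrac12\qquad(r\le\Re u\le L-r).\label{free}
\end{gather}
Finally, we shall detect the zeros by means of the bound
\begin{equation}\label{detect}
|t(x+i\pi/2)|\le1-c\qquad\text{if }|x_j-x|\le1\text{ for some }j .
\end{equation}

\section{Action of local operators at low energy}\label{sec-low}

\subsection{Invariance under shifts of the spectral parameters}

\begin{prop}\label{prop-boost}
Let $D(u)=\moy{M_1(u_1)\cdots M_n(u_n)}$. For real $u_j$ and $s$ in the strip,
\[
D(u_1+s,\dots,u_n+s)\approx D(u_1,\dots,u_n).
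\]
\end{prop}

\begin{proof}
By \eqref{Ohat}, $\moy\bM\approx\moy{\bM^{-1}}$ at real arguments. Let $F(s)$ be the left hand side above, and let $\tilde F(s)=\moy{M_n(u_n+s)\cdots M_1(u_1+s)}^\vee$, with $\vee$ applied to every auxiliary space. By \eqref{cross}, $F(s)\approx\tilde F(s+i\pi)$ and $\tilde F(s)\approx F(s+i\pi)$ for real $s$. Both functions are holomorphic and $2L$-periodic. The Fourier coefficients of $F\pm\tilde F$ at frequency $p$, multiplied by $1\mp e^{-p\pi}$, are thus $O(N^{-\infty}(1+|p|)^{-\infty})$. Only the constant term of $F+\tilde F$ survives.
\end{proof}

\subsection{The spin}

\begin{lemma}\label{lem-C}
Let $Y$ be holomorphic on $[p,p']+i[0,\pi]$, with $Y(u+i\pi)\approx-Y(u)$ on $[p,p']$. For $z$ in the strip with $p+1\le\Re z\le p'-1$,
\begin{equation}\label{Cauchy}
Y(z)\approx\frac1{2\pi i}\Big(\int_{p'}^{p'+i\pi}-\int_p^{p+i\pi}\Big)\frac{Y(u)\,du}{\sinh(u-z)} .
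\end{equation}
\end{lemma}

\begin{proof}
In Cauchy's formula with this kernel, the horizontal sides combine into the integral of $Y(u)+Y(u+i\pi)$. A Cauchy integral and its derivatives are bounded, up to the contour, by finitely many derivatives of the density.
\end{proof}

Let $aE\le c$ and $\Pi=\Pi_{E,\vs}$. By \eqref{free}, we may define for $r\le|\Re u|\le L-r$
\begin{equation}\label{Ydef}
Y(u)=\vs\,\Pi\,(\vs T(u))^{-1/2}S(u)\,(\vs T(u))^{-1/2}\,\Pi,\qquad
I_\pm=\pm\frac1{2\pi i}\int_{\pm r}^{\pm r+i\pi}e^{\pm u}\,Y(u)\,du .
\end{equation}

\begin{prop}\label{prop-spin}
One has
\[
\Pi j_0(1)\Pi=\tfrac12(I_++I_-)+O(aE^2),\qquad \Pi j_1(1)\Pi=\tfrac12(I_--I_+)+O(aE^2).
\]
Moreover, $\|\Pi_{E,\vs}\,j_\mu(1)\,\Pi_{E,\vs}\|\le CE$ for all $E\ge1$.
\end{prop}

\begin{proof}
We have $\|Y\|\le C$, and $Y(u+i\pi)\approx-Y(u)$ by \eqref{Scross} and the inversion relation. Apply \eqref{Cauchy} on $[r,L-r]$ with $z=\ell+v$. Use $Y(u+L)=-Y(u)$ on the right side of the rectangle, and replace the kernel by its leading exponential. For $|v|\le1$, $\Im v\ge0$, this gives
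\[
a^{-1}Y(\ell+v)=\tfrac12\big(e^{-v}I_++e^{v}I_-\big)+O(a^2E^3),
\]
and the same formula can be differentiated in $v$. On the range of $\Pi$ we have $\Pi\Sigma\Pi\approx(\vs T)^{1/2}Y(\vs T)^{-1/2}$, and $\vs T(\ell+v)=1+O(aE)$ together with its derivative. The two formulae now follow from \eqref{Sigl}. Since $\|I_\pm\|\le CE$, the last assertion holds for $aE\le c$. For $aE>c$ it follows from $\|j_\mu\|\le C/a$.
\end{proof}

\subsection{The derivative of the Hamiltonian}

Let $\dot h_n=\partial_Lh_n$, at fixed $\gamma$.

\begin{prop}\label{prop-hdot}
Let $\Pi=\Pi_{E,+}-|\Omega\rangle\langle\Omega|$. Then $\|\Pi\,\dot h_n\Omega\|\le C(aE)^2$ for all $E\ge1$.
\end{prop}

\begin{proof}
We may assume that $aE\le c$ and $n=1$. Let $Z=R^{-1}\partial_LR$. The zeros of the eigenvalues of $R$ do not move with $L$, so $Z$ is holomorphic in $|\Re z|<L$. By \eqref{Ras} and the maximum principle, its traceless part is bounded for $|\Re z|\le L-C_0$, $|\Im z|\le\pi$, uniformly in $L$. Put
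\[
F(u,v)=\Pi\,\tr\big[Z(u-v)M_1(u)M_2(v)\big]\Omega .
\]
Scalars in $Z$ do not contribute, because $\Pi\Omega=0$. Since $Z(z)+Z(-z)$ is a scalar and $Z$ commutes with $R$, \eqref{RTT} gives $F(u,v)=-F(v,u)$.

Let $u$ be real and $v$ in the strip, with $R=R_{12}(u-v)$ invertible. Let $O$ act on $V_1$, so that $\hat OM_1\approx M_1O$. Using \eqref{RTT} to reorder the two rows, we get $\hat OM_2M_1\approx RM_1M_2OR^{-1}$. Multiply by an operator $O'$ on $V_2$, take the trace and apply the result to $\Omega$. With \eqref{Ohat} and \eqref{cross}, we find that for any matrix $X$ on $V\otimes V$
\[
\tr[XM_1(u+i\pi)M_2(v)]\,\Omega\approx T(u)^{-1}\tr[\mathcal A(X)M_1(u)M_2(v)]\,\Omega .
\]
Here $\mathcal A(O\otimes O')=O^\vee R^{-1}O'R$, that is $\mathcal A(X)=((R^{-1})^\vee X)^\vee R$ with $\vee$ acting on $V_1$. Since $(R(z)^{-1})^\vee=-R(z+i\pi)/q(z)$, we have
\[
\mathcal A(Z(z+i\pi))=q^{-1}\,\partial_L(qR^{-1})\,R=\partial_L\log q-Z(z).
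\]
Hence $F(u+i\pi,v)\approx-T(u)^{-1}F(u,v)$. The function $G=T(u)^{-1/2}T(v)^{-1/2}F$ is therefore antiperiodic in each variable in the sense of Lemma~\ref{lem-C}, and it is bounded for $r\le\Re u,\Re v\le L-r$.

For real $u$ near $\ell$, apply \eqref{Cauchy} in $v$ on $[r,L-r]$. For $v$ on the vertical sides of this rectangle, apply it in $u$ on $[r+1,L-r-1]$; this choice keeps $R(u-v)$ invertible. Each kernel is $O(aE)$ near $\ell$, so $F$ and $\partial_uF$ are $O((aE)^2)$ at $(\ell,\ell)$. Finally $Z(0)=0$ and $Z'(0)=i\dot h+\text{const}$, so that $\partial_uF(\ell,\ell)=i\,\Pi\dot h_1\Omega$.
\end{proof}

\section{The ground state at the critical line}\label{sec-crit}

\begin{prop}\label{prop-crit}
For every neutral local operator $A$, the limit $\lim_{L\to\infty}\lim_{N\to\infty}\moy A$ exists.
\end{prop}

\begin{proof}
Take $A$ self-adjoint. By Proposition~\ref{prop-spec}(iii), it suffices to show that $|\partial_L\moy A|\le Ce^{-\kappa^2L/6}$ for $N\ge N_0(L)$, with $N_0$ locally bounded. Let $\bar H=H-E_0$, and let $Q$ project on the orthogonal complement of $\Omega$ and $\Omega'$. Put
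\[
d_n=\tfrac14(\dot h_{n-1}+2\dot h_n+\dot h_{n+1})-\moy{\dot h_n} .
\]
Then $d_n\Omega=\frac14(2+U+U^{-1})(\dot h_n-\moy{\dot h_n})\Omega$ lies in the range of $Q$. Since $\Omega$ is the simple lowest state of its momentum sector, perturbation theory gives
\begin{equation}\label{pert}
\partial_L\moy A=-2\sum_n\Re\int\frac{\mu_n(d\epsilon)}{\epsilon},\qquad \mu_n(\cdot)=\moy{d_n\Omega,\,1_{\bar H\in\cdot}\,QA\Omega}.
\end{equation}

We need three estimates. First, $\|d_n\|\le Ce^{-\kappa L}$, since $h_n$ is analytic in $e^{-\kappa L}$. Second,
\[
\|1_{\bar H\le\epsilon}\,d_n\Omega\|\le C\epsilon^2 .
\]
For $\vs=1$ this is Proposition~\ref{prop-hdot} with \eqref{glob}. For $\vs=-1$ it follows from $|2+U+U^{-1}|=|U+1|^2\le C\epsilon^2$. Third,
\[
\|1_{\bar H\le\epsilon}\,QA\Omega\|\le C\epsilon^\kappa .
\]
Indeed, an eigenvector in the range of $1_{\bar H\le\epsilon}Q$ has a zero, and by \eqref{glob} this zero is at distance at least $\log(1/\epsilon)-C$ from $\ell+L\mathbb Z$. By \eqref{detect} and \eqref{com2}, the eigenvectors with a zero within distance $1$ of the line $\Re u=x$ have total weight at most $Ce^{-2\kappa|x-\ell|}$ in $A\Omega$. It remains to sum over unit steps in $x$.

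Thus $|\mu_n|([0,\epsilon])\le C\min(e^{-\kappa L},\epsilon^{2+\kappa})\le Ce^{-\kappa^2L/6}\epsilon^{2+\kappa/2}$.

We now localise as in \cite{HK}. Let $|n|$ be the distance to the origin on the ring. Set $\epsilon_n=(1+|n|)^{\delta-1}$, where $\delta>0$ satisfies $(1-\delta)(1+\kappa/2)>1$. Let $\chi$ be a smooth even compactly supported function, equal to $1$ near $0$. The part $\chi(\epsilon/\epsilon_n)/\epsilon$ of $1/\epsilon$ contributes at most $Ce^{-\kappa^2L/6}\epsilon_n^{1+\kappa/2}$ to the $n$-th term of \eqref{pert}, and this is summable. The remaining part is odd, and equals $\int g(\epsilon_nt)e^{-it\epsilon}dt$ with $g$ odd, bounded and rapidly decreasing. Its contribution is therefore
\[
-\int g(\epsilon_nt)\,\moy{[e^{itH}d_ne^{-itH},A]}\,dt ,
\]
which is $O(e^{-\kappa L}(1+|n|)^{-2})$ by \eqref{LR}.
\end{proof}

From now on $L\to\infty$ along an arbitrary sequence, and $N=N(L)$. We take $N(L)$ so large that each error denoted by $\approx$ is $O(a^\infty)$, that $y\to y_0$ in Proposition~\ref{prop-spec}, and that the mean values of local operators differ by $o(1)$ from their thermodynamic limits. A diagonal argument allows this. The limits below do not depend on these choices, so they are also the iterated limits $\lim_L\lim_N$.

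A \emph{word} is a product $X_1(u_1)\cdots X_n(u_n)$, with $X_j\in\{T,S\}$ and $0<\Im u_j<\pi$.

\begin{cor}\label{cor-words}
The mean value of every word converges. The limit is invariant under $u_j\mapsto u_j+s$, $s\in\mathbb R$.
\end{cor}

\begin{proof}
These mean values are holomorphic and bounded by $2^n$. By Proposition~\ref{prop-boost}, their Taylor coefficients at $(s,\dots,s)$ agree asymptotically with those at $(\ell,\dots,\ell)$. By Corollary~\ref{cor-mix}(iii), the latter are mean values of operators with fixed support. These operators converge to neutral ones, because the six-vertex R-matrix conserves $\sigma^x_1+\sigma^x_2$. We conclude by Proposition~\ref{prop-crit} and Vitali's theorem.
\end{proof}

\section{The space of states of the continuum theory}\label{sec-states}

By \eqref{cross}, the words span a $*$-algebra, and Corollary~\ref{cor-words} defines a state on it. Its GNS representation consists of a separable Hilbert space $\cH$, a cyclic vector $\Omega$, and operators $T(u),S(u)$ of norm at most $2$. Objects on the chain now carry a subscript $L$. By shift invariance, there is a strongly continuous unitary group $V(s)$ fixing $\Omega$ with
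\begin{equation}\label{Vs}
V(s)T(u)V(s)^*=T(u+s),\qquad V(s)S(u)V(s)^*=S(u+s).
\end{equation}

Choose an orthonormal basis of $\cH$ made of linear combinations of words applied to $\Omega$. Orthonormalise a slowly growing number of the corresponding vectors on the chain. This gives partial isometries $\iota_L$ from $\cH$ to the space of the chain such that $\|\iota_LA\Omega-A_L\Omega_L\|\to0$ for every word $A$. We write $X_L\to X$ if $\sup\|X_L\|<\infty$ and $\|X_L\iota_L\psi-\iota_LX\psi\|\to0$ for all $\psi\in\cH$. Words converge in this sense. This convergence is preserved by products, dominated integrals, and continuous functions of the commuting normal operators $T_L(u)$.

\begin{prop}\label{prop-part}
\textup{(i)} There is a projection-valued measure on $\cW$, acting in $\cH$, such that $T(u)=b_\w(u)$ and $f(\w,\vs)_L\to f(\w,1)$ for every bounded continuous $f$. It is carried by the multisets with $y_0\le y_j\le\pi-y_0$, and the projection on $\w=\emptyset$ is $|\Omega\rangle\langle\Omega|$.

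\textup{(ii)} $T_L(u)$, $S_L(u)$ and $\Sigma_L(u)$ also converge for real $u$. The limits $T,S$ are weakly continuous up to the real axis, and $\Sigma=ST^{-1}$ is a self-adjoint unitary.
\end{prop}

\begin{proof}
(i) Let $A$ be a word. By \eqref{com1},
\begin{equation}\label{tight}
\|(T_L(x+i\pi/2)-1)A_L\Omega_L\|\le C_Ae^{-\kappa|x|},\qquad|x|\le\ell .
\end{equation}
Consider the joint spectral measure of $(\w,\vs)$ in the vector $A_L\Omega_L$. By \eqref{detect}, the event that some $|x_j|$ exceeds $R$ has weight $O(e^{-2\kappa R})$. For fixed $R$ and $x$, a sufficiently large number of zeros with $|x_j|\le R$ forces $|t(x+i\pi/2)|\le\frac12$. By \eqref{tight}, this has weight $O(e^{-2\kappa|x|})$, which is small for large $x$. So the measures are tight on $\cW$. On a compact subset of $\cW$, the sign $\vs=-1$ forces $t(x+i\pi/2)$ to be near $-1$ for large $x$ and $L$. Hence the weight of $\vs=-1$ tends to $0$.

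On compact sets $\mathcal B_\w\to b_\w$ uniformly, and the functions $\w\mapsto b_\w(u)$ separate points. By the Stone--Weierstrass theorem, $f(\cdot,1)$ is approximated on any compact set by a continuous function of finitely many $b_\w(u_i)$, with no larger supremum. Together with tightness, this shows that $f(\w,\vs)_L$ converges. The limits form a representation of the bounded continuous functions on $\cW$, which by tightness comes from a projection-valued measure. The last two assertions follow from Proposition~\ref{prop-spec}.

(ii) For $T$ this follows from (i). On the range of $\Pi=\Pi_{E,+}$, the inverse $T_L(u)^{-1}$ is bounded by a constant $C_E$ for $0\le\Im u\le y_0/4$. By Corollary~\ref{cor-mix}(ii) and the reflection $\Sigma_L(\bar u)=\Sigma_L(u)^*$, the holomorphic function $\Pi\Sigma_L\Pi$ is then uniformly bounded for $|\Im u|\le y_0/4$. So $\Pi S_L\Pi$ is asymptotically equicontinuous up to the real axis. Since \eqref{com1} holds for real $v$, the vectors $S_L(v)A_L\Omega_L$ are also tight, and the cutoff $E$ can be removed.
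\end{proof}

In particular $P^\pm$, $K$ and $P$ are commuting self-adjoint operators on $\cH$. By \eqref{Vs} and \eqref{bas}, $V(s)P^\pm V(s)^*=e^{\mp s}P^\pm$. Hence $V(s)$ and $e^{i(tK-xP)}$ generate a unitary representation of the Poincar\'e group, with positive energy $K$. On $\Omega^\perp$ there are at least two zeros, so
\begin{equation}\label{gap}
\sqrt{P^+P^-}\ \ge\ \sum_j\sin y_j\ \ge\ m_*:=2\sin y_0 .
\end{equation}
By \eqref{loc}, the lattice translations converge:
\begin{equation}\label{transl}
e^{it(H-E_0)/a}\,U^n\to e^{i(tK-xP)}\qquad\text{when } na\to x .
\end{equation}
Finally, \eqref{RTT} and the conservation of $\sigma^x_1+\sigma^x_2$ give in the limit
\begin{equation}\label{cocycle}
[S(u),T(v)]=[S(v),T(u)] .
\end{equation}

\section{Correlation functions in the continuum limit}\label{sec-corr}

\subsection{Existence of the limit}

For $f\in C_c^\infty(\mathbb R^2)$, define on the chain
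\begin{equation}
j_{\mu,L}(f)=a\sum_n\int dt\,f(t,na)\,e^{itH/a}\,j_\mu(n)\,e^{-itH/a}.
\end{equation}

\begin{theorem}\label{th-main}
Let $0<\gamma<\pi$. For all $n$, all $\mu_i\in\{0,1\}$ and all $f_i\in C_c^\infty(\mathbb R^2)$, the limit
\[
\lim_{L\to\infty}\ \lim_{\substack{N\to\infty\\ N\text{ even}}}\moy{j_{\mu_1,L}(f_1)\cdots j_{\mu_n,L}(f_n)}=\moy{\Omega,\,j_{\mu_1}(f_1)\cdots j_{\mu_n}(f_n)\,\Omega}
\]
exists. On the subspace of $\cH$ which it generates from $\Omega$, the Hermitian covector field $j_\mu$ satisfies the Wightman axioms: it is tempered, Poincar\'e covariant and local, the energy is positive, and the vacuum is unique. Moreover $\partial_tj_1=\partial_xj_0$, and the mass operator on $\Omega^\perp$ is bounded below by
\[
m_*=\begin{cases}2,&\gamma\le\pi/2,\\ 2\sin(\pi\xi/2),&\gamma\ge\pi/2.\end{cases}
\]
\end{theorem}

\begin{proof}
The inner limit exists by Proposition~\ref{prop-spec}(iii) and \eqref{LR}.

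\emph{The field at a point.} Let $\Pi_E=1_{K\le E}$ in $\cH$, where $E$ is not one of the countably many eigenvalues of $K$. Then $(\Pi_{E,+})_L\to\Pi_E$. The operators $Y$ and $I_\pm$ of \eqref{Ydef}, with $\vs=1$, therefore converge. Passing to the limit in \eqref{Cauchy} at fixed $z$, we get $Y(z)=\pm2I_\pm e^{\mp z}+O(e^{-3|\Re z|})$ as $\Re z\to\pm\infty$. Hence
\begin{equation}\label{jpm}
\Pi_E\,j_\pm\,\Pi_E:=\pm\tfrac12\lim_{u\to\pm\infty}e^{\pm u}\,\Pi_ES(u)\Pi_E=I_\pm
\end{equation}
defines, consistently in $E$, two forms on the vectors of bounded energy. Put $j_0=\frac12(j_++j_-)$ and $j_1=\frac12(j_--j_+)$. By Proposition~\ref{prop-spin}, $\Pi_Ej_\mu\Pi_E$ is the limit of its lattice analogue. It is Hermitian and has norm at most $CE$.

Let $\Lambda=1+K$ in $\cH$, and $\Lambda_L=1+(H-E_0)/a$. Split $j_\mu(1)=j^{\rm ev}+j^{\rm odd}$ into the parts which commute and anticommute with $\vs$. By \eqref{glob} and a dyadic decomposition in $K$, the bound $CE$ shows that $\Lambda_L^{-2}j^{\rm ev}\Lambda_L^{-2}$ is uniformly bounded. It also shows that this operator differs from its compression to $K\le E$ by $O(1/E)$. Therefore
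\begin{equation}\label{jev}
\Lambda_L^{-2}\,j^{\rm ev}\Lambda_L^{-2}\to\Lambda^{-2}j_\mu\Lambda^{-2}.
\end{equation}

\emph{The staggered part.} Let $\mathcal UX=UXU^{-1}$. If $X$ anticommutes with $\vs$, then
\[
(1+\mathcal U)X=(U-\vs)XU^{-1}+\vs X(U^{-1}-\vs).
\]
By \eqref{glob}, $\|\Lambda_L^{-1}((1+\mathcal U)X)\Lambda_L^{-1}\|\le Ca\|X\|$. In the smeared field, insert $1=\frac14((1+\mathcal U)+(1-\mathcal U))^2$. By summation by parts, each factor $1-\mathcal U$ acts on $f$ and also gives $O(a)$. Since $\|j^{\rm odd}\|\le C/a$, the contribution of $j^{\rm odd}$ to $\Lambda_L^{-2}j_{\mu,L}(f)\Lambda_L^{-2}$ is $O(a)$.

\emph{Products.} Let $j_\mu(f)=\int f(t,x)\,e^{i(tK-xP)}j_\mu e^{-i(tK-xP)}\,dt\,dx$. By \eqref{transl} and \eqref{jev}, $\Lambda_L^{-2}j_{\mu,L}(f)\Lambda_L^{-2}\to\Lambda^{-2}j_\mu(f)\Lambda^{-2}$. As in \cite{FH}, the relation $[\Lambda,j_\mu(f)]=j_\mu(i\partial_tf)$ gives
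\[
\Lambda^p\,j_\mu(f)\,\Lambda^{-p-4}=\sum_{s=0}^{p+2}\binom{p+2}s\Lambda^{-2}j_\mu\big((i\partial_t)^sf\big)\Lambda^{-2-s},
\]
both on the chain and in $\cH$. These operators are therefore bounded by a Schwartz seminorm of $f$, and they converge. So $j_\mu$ is a tempered operator-valued distribution on the invariant domain $\cD=\bigcap_p\operatorname{Dom}\Lambda^p$. Applying the product of the operators $\Lambda^{4i-4}j_{\mu_i}(f_i)\Lambda^{-4i}$ to $\Omega$, we obtain the convergence of the correlation functions.

\emph{Covariance and locality.} By \eqref{Vs} and \eqref{jpm}, $V(s)j_\pm V(s)^*=e^{\mp s}j_\pm$, which is the transformation law of a covector. If $|x-x'|>v_*|t-t'|$ on the supports of $f$ and $g$, then $\|[j_{\mu,L}(f),j_{\nu,L}(g)]\|=O(a^\infty)$ by \eqref{LR}. The commutator of the limit fields thus vanishes in this open cone. Every spacelike vector can be boosted into the cone, so locality follows from covariance. The statements on the spectrum and the vacuum are Proposition~\ref{prop-part} and \eqref{gap}.

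Finally, let $u\to\pm\infty$ in \eqref{cocycle}. By \eqref{bas} and \eqref{jpm},
\begin{equation}\label{jT}
[j_\pm,T(v)]=i[P^\pm,S(v)] .
\end{equation}
Letting $v\to-\infty$ with the upper sign gives $[P^-,j_+]=[P^+,j_-]$, that is $\partial_tj_1=\partial_xj_0$.
\end{proof}

\begin{rem}
In our units the predicted soliton mass is $1$, and $m_*$ is the predicted mass gap of the vacuum sector \cite{DHN,Lut}. It is the two-soliton threshold in the repulsive regime $\gamma\le\pi/2$, and the mass of the first breather in the attractive one. In the repulsive regime, Proposition~\ref{prop-part} gives $y_j=\pi/2$. The energy and momentum are then $\sum_j\cosh x_j$ and $\sum_j\sinh x_j$, over an even number of rapidities.
\end{rem}

\subsection{The coupling constant}

Let $\Delta_m(t,x)=\frac1{4\pi}\int e^{-im(t\cosh s-x\sinh s)}ds$ be the two-point function of a free scalar field of mass $m$.

\begin{theorem}\label{th-sg}
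Let $0<\gamma<\pi$. There is a finite non-zero measure $\rho$ on $[m_*,\infty)$ such that, for points $X,X'$ of space-time,
\[
\moy{\Omega,j_\mu(X)j_\nu(X')\Omega}=\partial_\mu\partial'_\nu\int\rho(dm)\,\Delta_m(X-X'),
\]
and
\begin{equation}\label{thr}
\int m^p\,\rho(dm)<\infty\quad\Longleftrightarrow\quad p<\frac{4\gamma}\pi .
\end{equation}
Moreover, $j_\mu$ is not a generalised free field.
\end{theorem}

\begin{proof}
We have $\moy{S(u)}=0$, since $S_L$ anticommutes with $\prod_n\sigma_n^z$ and $\Omega_L$ is an eigenvector of this product. On $\{0<K\le E\}$ the operator $1-T(i\pi/2)$ has a bounded inverse. We may therefore define $\Phi=(1-T(i\pi/2))^{-1}S(i\pi/2)\Omega$ on each of these spectral subspaces. By \eqref{cocycle}, \eqref{bas} and \eqref{jpm},
\begin{equation}\label{Phi}
S(u)\Omega=(1-T(u))\Phi,\qquad j_\pm\Omega=iP^\pm\Phi .
\end{equation}
Let $\nu$ be the spectral measure of $\Phi$, a locally finite measure on $\cW\setminus\{\emptyset\}$. By \eqref{Vs} it is invariant under the shifts $\w\mapsto\w+s$. So $\nu=\nu_0\otimes ds/4\pi$, with $\nu_0$ carried by $\{P^+=P^-\}$. Let $\rho$ be the image of $\nu_0$ under $m=\sqrt{P^+P^-}$. The formula for the two-point function follows from \eqref{Phi}.

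For real $u$, put $\phi_u=1-b_\w(u)$. Then $\int|\phi_u|^2d\nu=\|\Sigma(u)\Omega\|^2=1$, so $\rho\ne0$. By \eqref{Phi},
\[
\moy{\Sigma(u)\Sigma(v)}=\int\bar\phi_u\phi_v\,d\nu,\qquad g(u-v):=\moy{S(u)S(v)}=-\int\phi_u\phi_v\,d\nu .
\]
We have $|g|\le1$. Also $g(z)\to0$ as $|z|\to\infty$, since distant shifts of a compact subset of $\cW\setminus\{\emptyset\}$ are disjoint from it.

On the chain, let $\bM=M_1(u)M_2(v)$ and $R=R_{12}(u-v)$. Then $\Sigma(u)\bM\approx\bM\sigma^x_1$, and \eqref{RTT} gives $\Sigma(v)\bM\approx\bM R^{-1}\sigma_2^xR$. For the weights \eqref{6v}, a computation in the two-dimensional space of opposite spins gives
\[
\{\sigma_1^x,R^{-1}\sigma_2^xR\}=2\big(1-k+k\,\sigma^x_1\sigma^x_2\big),\qquad k=k(u-v),\qquad k(z)=\frac{\sinh^2\kappa z}{\sinh^2\kappa z+\sin^2\gamma}.
\]
Taking the trace and the mean value, we obtain in the limit $\Re\moy{\Sigma(u)\Sigma(v)}=1-k+kg$. Since $\Re\phi_u=|\phi_u|^2/2$, we also have $\Re(\bar\phi_u\phi_v+\phi_u\phi_v)=\frac12|\phi_u|^2|\phi_v|^2$. Combining these identities,
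\begin{equation}\label{Gamma}
\Gamma(z):=\int|\phi_z|^2|\phi_0|^2\,d\nu=2\,(1-k(z))\,(1-\Re g(z))\sim8\sin^2\!\gamma\ e^{-2\kappa|z|}\qquad(|z|\to\infty).
\end{equation}

Let $0<s<2$. By \eqref{bas}, $|\phi_u|\le C\min(1,P^\pm e^{\mp u})$, and the reverse inequality holds, with another constant, when $e^{\pm u}\ge CP^\pm$. Hence $\int e^{\pm su}|\phi_u|^2du\asymp(P^\pm)^s$, uniformly in $\w$. By Tonelli's theorem,
\[
\int e^{sz}\,\Gamma(z)\,dz=\frac1{4\pi}\int d\nu_0\int e^{su}|\phi_u|^2du\int e^{-sv}|\phi_v|^2dv\ \asymp\int m^{2s}\rho(dm).
\]
By \eqref{Gamma}, the left hand side is finite exactly when $s<2\kappa$. This proves \eqref{thr} for $0<p<4$, and then for all $p$ because $m\ge m_*$. In particular $\rho$ is finite. The last assertion is proved in Appendix~\ref{app-gff}.
\end{proof}

\begin{rem}
Think of $j_\mu$ as $\partial_\mu\varphi$. The Wightman field $\Box\varphi:=\partial_tj_0-\partial_xj_1$ has the spectral measure $m^4\rho(dm)$. By \eqref{thr}, $m^{-2d}$ is integrable for this measure exactly when
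\[
d>2-\frac{2\gamma}\pi=\frac{\beta^2}{4\pi},\qquad\beta^2=8(\pi-\gamma).
\]
Thus $\Box\varphi$ has the scaling dimension of $\sin\beta\varphi$, as the sine-Gordon equation requires. In particular, different values of $\gamma$ give different fields. On the chain, with time rescaled by $a$,
\[
\partial_tj_0(n+1)-a^{-1}\big(j_1(n+1)-j_1(n)\big)=ia^{-2}[h_n,\sigma_n^x+\sigma_{n+1}^x].
\]
By \eqref{hcrit}, the right hand side is $\sigma_n^y\sigma_{n+1}^z+\sigma_n^z\sigma_{n+1}^y$ times a constant of order $a^{-\beta^2/4\pi}$. Theorem~\ref{th-main} therefore also gives the convergence of this renormalised operator, jointly with $j_\mu$, to $\Box\varphi$.
\end{rem}

\section{Conclusion}

We have shown that the time-dependent correlation functions of the hard-axis spin of the XYZ chain converge, at every coupling, to those of a massive non-Gaussian Wightman field, whose interaction term has the dimension predicted by Luther. Apart from the Yang--Baxter equation, unitarity and crossing, only the elementary asymptotics of the R-matrix were needed.

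Several questions are left open. The first is the particle content. We have proved that energy and momentum are sums over finitely many rapidities, and we have bounded the gap from below by its predicted value. We have not shown that each breather is present, nor computed the scattering matrix. The second concerns $\sigma^y$ and $\sigma^z$, which should converge to the exponentials of $\pm i\beta\varphi/2$. For them, the analogue of Lemma~\ref{lem-C} has a constant term, whose size our method does not fix. The third is the open chain of \cite{NT}, whose boundary fields should produce the boundary sine-Gordon model. Proposition~\ref{prop-mix} applies to each row of the boundary monodromy matrix, but a substitute for the translation operator is needed.

\appendix

\section{Proof of Proposition~\ref{prop-mix}}\label{app-mix}

Shift $u$ so that the sites have spectral parameter $0$. An operator which is trivial on the auxiliary space remains so under conjugation by the R-matrices of further sites. Hence the $3\times3$ matrix $B=(B_{\alpha'\alpha})$ is the product of $n$ one-site matrices. Each of them vanishes at $u=0$, because $R(0)=\mathsf P$. The entries of $B$ are holomorphic for $|\Im u|\le y_0$, their norms are $L$-periodic, and $B_{\alpha'\alpha}(\bar u)=B_{\alpha'\alpha}(u)^*$. It is therefore enough to bound them by $Cn^3$ on one of the lines $\Im u=\pm y_0$. Indeed, the maximum principle then gives
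\[
\|B_{\alpha'\alpha}(u)\|\le Cn^3\,\Big|\tanh\frac{\pi u}{4y_0}\Big|^n,
\]
and periodicity allows us to take $|\Re u|\le\ell$.

For $\Im u=y$ with $|y|\le y_0$, put
\[
W_j=q(u)^{-1}R_{1j}(u)R_{2j}(\bar u),\qquad G=\mathsf P_{12}R_{12}(2iy).
\]
The Yang--Baxter equation reads $G\,R_{1j}(u)R_{2j}(\bar u)=R_{1j}(\bar u)R_{2j}(u)\,G$. With \eqref{Rid} it gives $W_j^*GW_j=G$, so the same holds for $W=W_n\cdots W_1$.

The matrix $G$ is Hermitian and diagonal in the Bell basis. It equals $1$ at $y=0$ and is invertible for $|y|<y_0$. Its eigenvalues $g_i(y)$ are thus positive there, and the entries of $W$ satisfy
\[
\|W_{ii'}\|^2\le g_{i'}(y)/g_i(y).
\]
Let $y\to\pm y_0$. Each $g_i$ vanishes at the endpoint to a finite order, possibly zero, which does not depend on $L$. Group the four indices according to this order. In the limit, $W$ is block triangular, and its diagonal blocks are bounded uniformly in $n$. In the expansion of $W_n\cdots W_1$, at most three factors can be off-diagonal. Hence $\|W\|\le Cn^3$ on both lines.

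Now identify $\operatorname{End}V$ with $V\otimes V$ by means of $\sigma^y$. Conjugation by $R_{0j}(u)$ becomes
\[
R_{1j}(u)\,(R_{2j}(u)^{-1})^\vee=-q(u)^{-1}R_{1j}(u)R_{2j}(u+i\pi).
\]
If $\xi\ge1$, take $\Im u=-\pi/2=-y_0$. Then $u+i\pi=\bar u$, and this operator is $-W_j$. If $\xi\le1$, take $\Im u=\pi\xi/2=y_0$. Then $u+i\pi=\bar u+i\pi/\kappa$, and by \eqref{Rper} it is $\sigma^x_2W_j\sigma_2^x$ up to a phase. In both cases the required bound follows.

It remains to consider the Ising limit. As $L\to0$, locally uniformly in $\lambda=\pi u/L$,
\[
\mathsf R\to\mathsf P\,e^{i\lambda(1+\sigma^z\otimes\sigma^z)/2}.
\]
For this limit, the one-site matrix $B$ annihilates $\sigma^z$ and maps $\sigma^x,\sigma^y$ to multiples of $\sigma^z$ on the auxiliary space. So the two-site matrix vanishes. For small $L$, the estimate of the proposition therefore holds on $|\Im\lambda|\le1$, with constants independent of $L$.

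\section{The limit is not a generalised free field}\label{app-gff}

We argue by contradiction, adapting the proof of the Jost--Schroer theorem \cite{SW}. Write $\partial_+=i[P^+,\cdot\,]$, $j=\partial_+j_+$ and $\Sigma=\Sigma(0)$, and let $W_R$, $W_L$ be the wedges $\pm x>|t|$. Suppose that $j_\mu$ is a generalised free field. Then $[j(f),j(g)]\Omega$ is a multiple of $\Omega$ for all $f,g$.

\emph{Step 1: locality of the monodromy.} For real $u_j$, consider the operators
\[
X_1(u_1)\cdots X_n(u_n)\,T(u_n)^{-1}\cdots T(u_1)^{-1},\qquad X_j\in\{T,S\}.
\]
By \eqref{Ohat}, they are limits of operators on the sites $1,\dots,N/2$. By \eqref{LR}, they commute weakly on $\cD$ with products of fields supported in $x<-v_*|t|$. Applied to $\Omega$ they give a total set, since a bounded holomorphic function in the strip is determined by its values on $\mathbb R$. Translating this family far to the right, we see that a polynomial in compactly supported fields vanishes on $\cD$ as soon as it annihilates $\Omega$. So $[j(f),j(g)]$ is a scalar on all of $\cD$. Moreover, by \eqref{Vs}, $\Sigma$ commutes weakly with $j(g)$ for every $g$ supported in $W_L$.

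\emph{Step 2: creation and annihilation parts.} Suppose that $\mathsf a=j(f)$ lowers the energy in some Lorentz frame by at least $\delta>0$. Then $[\mathsf a,\mathsf a^*]=c:=\|\mathsf a^*\Omega\|^2$. If $\psi$ has energy at most $E$ in that frame and $n=\lfloor E/\delta\rfloor$, then
\[
\prod_{s=0}^n(\mathsf a^*\mathsf a-sc)\,\psi=(\mathsf a^*)^{n+1}\mathsf a^{n+1}\psi=0,\qquad\text{so that}\qquad\|\mathsf a\psi\|^2\le nc\|\psi\|^2 .
\]
In particular, $\mathsf a=0$ if $c=0$. Every non-zero momentum transfer lowers or raises the energy in some frame. Also, $j$ has no component at zero momentum, being the derivative of a field with bounded matrix elements between vectors of bounded energy. By \eqref{gap}, $j$ therefore transfers only momenta of mass at least $m_*$. For real $f$ we thus have $j(f)=\mathsf a(f)+\mathsf a(f)^*$, where $\mathsf a(f)$ lowers $K$ by at least $m_*$, and
\begin{equation}\label{numb}
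\|j(f)\psi\|\le C_E\,\|j(f)\Omega\|\,\|\psi\|\qquad\text{for }\psi=\Pi_E\psi .
\end{equation}

\emph{Step 3: mass filters.} Let $\tilde j=T(0)\,j\,T(0)^{-1}$. By \eqref{jT}, $\tilde j=j-\partial_+^2\Sigma$, where $\Sigma$ is regarded as a field through its translates. So $[\tilde j(f),j(g)]=0$ for $f$ supported in $W_R$ and $g$ in $W_L$.

For a real smooth cutoff $\chi$ in the mass, let $j_\chi$ be the field obtained by multiplying the Fourier transform of the test function by $\chi$. We use the Bisognano--Wichmann theorem for a generalised free field \cite{BiW,GY}. It states that the closure of $\{j(g)\Omega:\ g\text{ real},\ \operatorname{supp}g\subset W_L\}$ consists of the one-particle vectors fixed by the imaginary boost of rapidity $i\pi$, with the appropriate sign, followed by the space-time reflection. Both operators commute with real functions of the mass. Hence $j_\chi(g)\Omega$ belongs to this closure, and similarly for $W_R$. Using \eqref{numb} for $j$ and for $\tilde j$, we obtain for the same supports
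\[
[\tilde j_{\chi_1}(f),j_{\chi_2}(g)]\,\Omega=0 .
\]

Take $\chi_1,\chi_2$ supported in intervals of length $m_*/3$. Up to exchanging the roles of the two fields, every mass in $\operatorname{supp}\chi_1$ is smaller than $m_*$ plus every mass in $\operatorname{supp}\chi_2$. By \eqref{gap}, the annihilation part of $j_{\chi_2}$ then maps $\tilde j_{\chi_1}(f)\Omega$ into $\mathbb C\Omega$. The component of the commutator vector orthogonal to $\Omega$ thus has only positive frequencies, as a function of the translation of $g$. It vanishes on an open set, hence identically.

Summing over a partition of unity in the mass, we get $[\tilde j(f),j(g)]\Omega\in\mathbb C\Omega$ for all $f$ and $g$. Taking negative frequencies in $g$ gives $\math\mathsf{} \mathsf a(g)\,\tilde j(f)\Omega\in\mathbb C\Omega$, and the same holds with $j$ in place of $\tilde j$. Since $P^+$ is bounded below on $\{0<K\le E\}$, we conclude that
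\begin{equation}\label{aSig}
\mathsf a(g)\,\Sigma(f)\,\Omega\in\mathbb C\Omega\qquad\text{for all test functions }f,g,
\end{equation}
where $\Sigma(f)$ denotes the space-time smearing of $\Sigma$.

\emph{Step 4: the contradiction.} Let $g$ be real and supported in $W_L$. Let $f\ge0$ be supported in $W_R$ with $\int f=1$, and put $\psi=\Sigma(f)\Omega\in\cD$. By Step~1 and $\|\Sigma(f)\|\le1$, we have $\|j(g)\psi\|\le\|j(g)\Omega\|$. On the other hand, \eqref{aSig} gives
\[
\|j(g)\psi\|^2=\|j(g)\Omega\|^2\,\|\psi\|^2+2\,|\moy{j(g)\Omega,\psi}|^2 .
\]
Let $f$ concentrate at the origin. Then $\psi\to\Sigma\Omega$, which is a unit vector, so $\moy{j(g)\Omega,\Sigma\Omega}=0$. By positivity of the energy, this extends from $W_L$ to all test functions $g$. By \eqref{Phi}, it means that
\[
\int F(P^+,P^-)\,(P^+)^2\,\phi_0\,d\nu=0
\]
for every smooth compactly supported $F\ge0$. But $\Re\phi_0=|\phi_0|^2/2$ and $\int|\phi_0|^2d\nu=1$. This contradiction completes the proof of Theorem~\ref{th-sg}.

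\end{document}
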